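\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{hypothesis}[theorem]{Hypothesis}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\hL}{\widehat\Lambda}
\newcommand{\step}[1]{\medskip\noindent{\bf \# #1}\smallskip\par}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inte}{int}

\title{Existence and non-existence of spreading speeds\\ in space-time stationary ergodic media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We consider reaction-advection-diffusion equations in $\R^d$ whose coefficients are stationary and ergodic in space and time, and we ask whether fronts have an asymptotic speed. For KPP reactions and bounded coefficients the answer is always yes: solutions spread with a deterministic convex shape and the equation homogenizes, with no decay of correlations and no smallness of the drift. We also treat growth rates that change sign, and drifts that are unbounded in both variables. In particular, every Gaussian flow with spatially integrable covariance has a finite deterministic front speed. Without the KPP condition the answer is no, already in one dimension, for monostable as well as ignition reactions. The positive results rely on sub-solutions that accept an exponential loss in order to follow a prescribed trajectory, and that recover this loss afterwards.
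\end{abstract}
\noindent{\bf AMS Class. No:} 35K57, 35B27, 35B40, 60K37

\section{Introduction}

\subsection{Model and physical background}

A flame in a turbulent gas, or a plankton bloom in the ocean, advances through a medium that fluctuates in both space and time. Such a medium is usually described by its statistics, and the first question is whether these statistics determine a speed of propagation. We refer to \cite{XinReview,XinBook} for the modelling and the history of this problem.

For Fisher-KPP reactions in static one-dimensional media, the speed was found by G\"artner and Freidlin \cite{GF,Freidlin}, and much finer results are now available \cite{DS,CDS}. Static media in higher dimension were approached through viscous Hamilton-Jacobi equations by Lions and Souganidis \cite{LS}. See also \cite{BN} for general heterogeneous media, and \cite{NR,LZ} for ignition reactions in static random media.

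Less is known when the medium is also random in time. Nolen and Xin \cite{NX} proved the existence of KPP speeds in ergodic incompressible flows, with constant diffusion and a homogeneous reaction. They assume that the supremum of the velocity over the whole space has a finite second moment. This excludes Gaussian flows with spatially decaying correlations, for which that supremum is infinite. For general operators, the best results that we know are those of Zlato\v{s} \cite{Z1,Z2}. He proved homogenization for bounded coefficients and a drift that is small compared to the growth rate, when the medium is either periodic in time or has decaying temporal correlations. To our knowledge, it has remained open whether stationarity and ergodicity alone produce a speed, and whether a speed exists in spatially unbounded flows. These are the questions addressed here.

We write $z=(t,x)\in\R^{1+d}$ and study
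\begin{equation}\label{eq:main}
u_t=\cL u+f(z,u),\qquad \cL u:=\tr\big(A(z)D^2u\big)-b(z)\cdot\nabla u,
\end{equation}
together with its linearization at zero,
\begin{equation}\label{eq:lin}
w_t=\cL w+r(z)w .
\end{equation}
The probability space $(\Omega,\P)$ carries a measurable, measure preserving and ergodic action $(\tau_z)_{z\in\R^{1+d}}$. A random field $g$ is stationary if $g(z+z',\omega)=g(z,\tau_{z'}\omega)$.

\begin{hypothesis}\label{hyp:medium}
The fields $A$, $b$, $r$ and $f(\cdot,u)$ are stationary and locally H\"older continuous, and $f$ is locally Lipschitz in $u$. There are constants $\lambda,r_+>0$ such that $\lambda I\le A\le\lambda^{-1}I$, $r\le r_+$ and $\partial_uf\le r_+$. Moreover,
\[
|b(t,x)|^2+|r(t,x)|\le g_1(t)+g_2(t,x),
\]
where $g_1,g_2\ge0$ are continuous stationary fields, $g_1$ does not depend on $x$, and
\[
\E\sup_{|t|\le1}g_1<\infty,\qquad \E\sup_{|z|\le1}g_2^{\,p}<\infty\quad\text{for some }p>d+1 .
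\]
\end{hypothesis}

\begin{hypothesis}[KPP condition]\label{hyp:kpp}
We have $f(z,1)\le0$, and there is a deterministic nondecreasing function $\mu\geq 0$ with $\mu(0^+)=0$ such that
\[
\big(r(z)-\mu(u)\big)u\le f(z,u)\le r(z)u\qquad\text{for }u\in[0,1].
\]
\end{hypothesis}

The growth rate $r$ may change sign and may be unbounded from below. To obtain convergence to the state $1$, we sometimes add the usual assumption that the medium is favorable everywhere.

\begin{hypothesis}\label{hyp:pos}
We have $f(z,u)\ge f_0(u)$, where $f_0\in C^1([0,1])$ is deterministic and positive on $(0,1)$, with $f_0(0)=f_0(1)=0$ and $r_-:=f_0'(0)>0$.
\end{hypothesis}

Hypotheses \ref{hyp:kpp} and \ref{hyp:pos} together imply $r\ge r_-$. All solutions of \eqref{eq:main} take values in $[0,1]$. We shall see that $b$ grows sublinearly almost surely, so the Cauchy problems are well posed for bounded solutions and the comparison principle holds. When we speak of \emph{localized data}, we mean a deterministic, compactly supported $u_0$ with $0\le u_0\le1$ that is not zero almost everywhere.

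\subsection{Heuristics and main results}

\subsubsection*{A condition for invasion}

In a static medium, the time needed to invade one point from another is subadditive, and this yields a speed. In a time-dependent medium, the second leg of a journey starts at a random time, and a front that is late meets a different environment. This is why decorrelation in time is assumed in \cite{Z2}, which relies on the subadditive theorems of \cite{ZZ}.

We avoid arrival times by using an idea of Bouin, Chan, Henderson and Kim \cite{BCHK}. In their study of the cane toads equation with a mortality trade-off, they carry a sub-solution on a moving ball through a lethal region, record the exponentially small amplitude that survives, and let it grow back at the end. The matching upper bound comes from the kernel of the linearized equation. For us, the point is that such a sub-solution is never late. It follows a trajectory fixed in advance, and bad luck costs amplitude rather than time. Amplitudes along a fixed trajectory are governed by the ordinary subadditive ergodic theorem.

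For $z=(t,x)$ and $z'=(t',x')$ with $t<t'$, let $W(z;z')$ be the value at $z'$ of the solution of \eqref{eq:lin} that equals $\1_{B(x,1)}$ at time $t$. Set
\[
q(z;z')=\inf_{y\in B(x',1)}W\big(z;(t',y)\big).
\]
By the comparison principle, for $t<t'<t''$,
\begin{equation}\label{eq:super}
0<q(z;z')\le W(z;z')\le e^{r_+(t'-t)},\qquad q(z;z'')\ge q(z;z')\,q(z';z'').
\end{equation}

\begin{proposition}\label{prop:kernel}
Assume Hypothesis~\ref{hyp:medium}. There is a deterministic concave function $\Lambda:\R^d\to\R$ such that, with $\hL(t,x):=t\Lambda(x/t)$, almost surely
\[
\lim_{L\to\infty}\frac1L\log W(Lz;Lz')=\lim_{L\to\infty}\frac1L\log q(Lz;Lz')=\hL(z'-z),
\]
locally uniformly on $\{t<t'\}$. Also, $n^{-1}\log q(0;(n,nv))\to\Lambda(v)$ in $L^1(\P)$ for each $v$.
\end{proposition}

Thus $\Lambda(v)$ is the growth rate of the linear problem for an observer moving at velocity $v$. Its sign decides the fate of the nonlinear problem.

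\begin{theorem}\label{thm:exp}
Assume Hypotheses \ref{hyp:medium} and \ref{hyp:kpp}, and let $u$ solve \eqref{eq:main} with localized data.
\begin{enumerate}
\item[(i)] Almost surely, $t^{-1}\log u(t,tv)\to\min\{\Lambda(v),0\}$ as $t\to\infty$, locally uniformly in $v\in\R^d$.
\item[(ii)] If $\Lambda(v)>0$, then $\displaystyle\lim_{\eta\to0}\limsup_{t\to\infty}\P\big(u(t,tv)<\eta\big)=0$.
\end{enumerate}
\end{theorem}

Part (ii) says that the population has order one at typical points of the invaded region, even though the medium may contain arbitrarily large hostile zones. Section~\ref{sec:exp} contains the proof.

\subsubsection*{The linear propagation regime}

Define the closed convex set
\[
S=\{v\in\R^d:\Lambda(v)\ge0\}.
\]
We call $\Lambda$ \emph{coercive} if $\Lambda(v)\to-\infty$ as $|v|\to\infty$. Our main result is the following.

\begin{theorem}\label{thm:hom}
Assume Hypotheses \ref{hyp:medium}, \ref{hyp:kpp} and \ref{hyp:pos}, and that $\Lambda$ is coercive. Then $S$ is compact with nonempty interior, and the following hold almost surely.
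\begin{enumerate}
\item[(i)] For localized data, for each compact set $S'\subset\inte S$ and each $\eps>0$,
\[
\lim_{t\to\infty}\inf_{v\in S'}u(t,tv)=1\qquad\text{and}\qquad\lim_{t\to\infty}\sup_{\dist(v,S)\ge\eps}u(t,tv)=0 .
\]
\item[(ii)] Let $G\subset\R^d$ be open, let $\theta\in(0,1]$, and let $u_L$ solve \eqref{eq:main} with $\theta\1_{LG}\le u_L(0,\cdot)\le\1_{LG}$. As $L\to\infty$, $u_L(Lt,Lx)$ tends to $1$ locally uniformly on $\{t>0,\ x\in G+tS\}$ and to $0$ locally uniformly on $\{t>0,\ x\notin\overline G+tS\}$.
\end{enumerate}
\end{theorem}

\begin{proposition}\label{prop:coercive}
Under Hypothesis~\ref{hyp:medium}, $\Lambda$ is coercive in each of the following cases.
\begin{enumerate}
\item[(a)] $\E\sup_{|t|\le1,\,x\in\R^d}|b|^2<\infty$. This includes every bounded drift.
\item[(b)] The field $b$ is Gaussian and $|\mathrm{Cov}(b_i(t,x),b_j(t',x'))|\le\Psi(|x-x'|)$, where $\Psi$ is bounded and nonincreasing with $\int_{\R^d}\Psi(|x|)\,dx<\infty$.
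\end{enumerate}
\end{proposition}

Case (a) removes from \cite{Z2} both the decay of temporal correlations and the smallness of the drift, for locally H\"older coefficients. It also contains the flows of \cite{NX}. In case (b) the moment condition on $b$ in Hypothesis~\ref{hyp:medium} is automatic. Nothing is required there of the dependence on time, so frozen flows are allowed. By convex duality, the speed of planar fronts in a direction $e$ has the Freidlin-G\"artner form
\[
\max_{v\in S}v\cdot e=\inf_{\gamma>0}\frac{H(\gamma e)}{\gamma},\qquad H(P):=\sup_{v}\big(\Lambda(v)+P\cdot v\big).
\]

The proof of Theorem~\ref{thm:hom} has two stages. We first bring an amplitude $e^{-o(L)}$ to every point of a macroscopic neighborhood of the target. We then let it grow back to $1$ in a time $o(L)$. This is done in Section~\ref{sec:hom}. Proposition~\ref{prop:coercive} is proved in Appendix~\ref{app:coercive}.

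\subsubsection*{Incompressible flows and the acceleration regime}

Unbounded flows may accelerate fronts; see \cite{XinBook} for this phenomenon in random shear flows. For incompressible flows, the set $S$ describes the invasion whether or not it is bounded.

\begin{theorem}\label{thm:flow}
Assume Hypotheses \ref{hyp:medium}, \ref{hyp:kpp} and \ref{hyp:pos}, with $A=I$ and $\nabla\cdot b=0$. Then $S$ has nonempty interior and, for localized data, $u(t,t\,\cdot)\to\1_S$ in $L^1_{\rm loc}(\R^d)$ almost surely. If $d=2$ and $b=(V(x_2),0)$, where $V$ is a stationary ergodic Gaussian process with positive variance, then $S$ is unbounded.
\end{theorem}

In the last example, the front travels along a fast and narrow jet at a loss and then recovers outside the jet, as in \cite{BCHK}. It shows that some assumption on the covariance is needed in Proposition~\ref{prop:coercive}(b). The proof is in Section~\ref{sec:flow}.

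\subsubsection*{Loss of the speed without the KPP condition}

If the front is not driven by its tail, amplitude cannot be traded for time, and the conclusion fails. Fix $g\in C^1([0,1])$ that vanishes on $[0,1/2]$ and at $1$, with $0<g(u)\le u$ on $(1/2,1)$.

\begin{theorem}\label{thm:counter}
There is a stationary ergodic, bounded and uniformly Lipschitz field $a\ge1$ on $\R^{1+1}$ with the following property. For $\alpha\in\{0,1\}$, let $u$ solve
\begin{equation}\label{eq:counter}
u_t=u_{xx}+\alpha u(1-u)+a(t,x)g(u),\qquad u(0,\cdot)=\1_{(-\infty,0)},
\end{equation}
and let $X(t)=\sup\{x:u(t,x)\ge1/2\}$. Then, almost surely,
\[
\liminf_{t\to\infty}\frac{X(t)}t\le3<4\le\limsup_{t\to\infty}\frac{X(t)}t .
\]
\end{theorem}

For $\alpha=0$ this is an ignition equation. For $\alpha=1$, it satisfies every assumption of Theorem~\ref{thm:hom} except the inequality $f\le ru$. The medium consists of corridors on a sequence of scales. We borrow this device from the counterexample of Ziliotto \cite{Ziliotto} in Hamilton-Jacobi theory, and from the walks and flows without asymptotic direction of Chaika and Krishnan \cite{CK} and Bakhtin and Li \cite{BL}. The construction is in Section~\ref{sec:counter}.

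\subsubsection*{}\vspace{-3em}
\subsubsection*{A moving ball estimate and a Harnack inequality}

The unbounded coefficients enter the proofs through the local quantity
\[
\beta(t,x)=1+\sup\big\{|b|^2(s,y)+|r|(s,y):|s-t|\le3,\ |y-x|\le3\big\}
\]
and the next two lemmas.

\begin{lemma}\label{lem:local}
There is $C=C(d,\lambda)$ such that the following hold.
\begin{enumerate}
\item[(i)] If $t'\ge t+1$ and $\gamma$ is a Lipschitz path with $\gamma(t)=x$ and $\gamma(t')=x'$, then
\[
q(z;z')\ge\exp\Big\{-C\int_t^{t'}\big(\beta(s,\gamma(s))+|\dot\gamma(s)|^2\big)ds\Big\}.
\]
\item[(ii)] If $t'\ge t+2$, then $W(z;z')\le e^{C\beta(z')}\,q\big(z;(t'+1,x')\big)$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:connect}
Assume Hypothesis~\ref{hyp:medium}. For each $K\ge0$ there is a deterministic $C_K>0$ such that the following hold almost surely. First, $\sup_{|z|\le L}\beta=o(L)$. Second, for all $R,\delta>0$ and all large $L$,
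\[
q(z;z')\ge e^{-C_K(t'-t)}\quad\text{whenever}\quad|z|,|z'|\le RL,\quad t'-t\ge\delta L,\quad|x'-x|\le K(t'-t).
\]
\end{lemma}

These lemmas and Proposition~\ref{prop:kernel} are proved in Section~\ref{sec:apriori}, which does not use the other sections. The method for Proposition~\ref{prop:kernel} is not new. Kingman's theorem is combined with a Harnack inequality in \cite{NX}, and for $A=I$ and bounded regular coefficients a closely related limit is obtained in \cite{KV}. Moment conditions with exponent above the dimension play the same role in \cite{Boivin,RSY,AT}. What we need in addition is uniformity in both endpoints for unbounded drifts.

We do not claim that the exponent $d+1$ is optimal. We also leave open the convergence to $1$ when the drift is compressible and $\Lambda$ is not coercive; only Theorem~\ref{thm:exp} applies there.

Throughout, locally uniform limits are checked along sequences $L\to\infty$, $z_L/L\to z$. Constants $c,C>0$ may change from line to line.

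\section{Proof of Theorem \ref{thm:exp}: the condition for invasion}\label{sec:exp}

\subsection{The upper bound}

Cover the support of $u_0$ by finitely many balls $B(y_i,1)$. Since $f\le ru$,
\[
u\le\min\Big\{1,\ \sum_iW\big((0,y_i);\cdot\big)\Big\}.
\]
Proposition~\ref{prop:kernel} gives the upper bound in (i).

\subsection{The lower bound}

Let $m(t,x)=\inf_{B(x,1)}u(t,\cdot)$ be the amplitude of $u$ at $(t,x)$. The next lemma records how it changes over one leg of a trajectory.

\begin{lemma}\label{lem:leg}
Let $\eta\in(0,1]$ and $h=t'-t>0$. Then
\begin{equation}\label{eq:leg}
m(z')\ge\min\big\{m(z),\,\eta e^{-r_+h}\big\}\,e^{-\mu(\eta)h}\,q(z;z').
\end{equation}
\end{lemma}

\begin{proof}
Call the minimum $m_0$, and let $w(s,y)=m_0e^{-\mu(\eta)(s-t)}W(z;(s,y))$. By \eqref{eq:super}, $w\le\eta$ for $s\in[t,t']$. Hence
\[
w_s-\cL w=(r-\mu(\eta))w\le f(\cdot,w).
\]
Since $w\le u$ at time $t$, we have $w\le u$ at time $t'$.
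\end{proof}

The minimum in \eqref{eq:leg} is a deliberate loss. We discard enough mass for the sub-solution to remain in the linear range during the whole leg. With many short legs, this loss is negligible on the exponential scale.

\begin{proposition}\label{prop:transport}
The following holds almost surely. Let $z_L/L\to z$ and $z_L'/L\to z'$ with $t<t'$. Let $u_L$ be solutions of \eqref{eq:main}, defined from time $t_L$ on, whose amplitudes satisfy $\log m_L(z_L)=o(L)$. Then
\[
\liminf_{L\to\infty}\frac1L\log u_L(z_L')\ge\min\{0,\hL(z'-z)\}.
\]
\end{proposition}

\begin{proof}
Fix an integer $N$ and write $z'-z=Nh(1,v)$. For $0\le k\le N$, set
\[
z_L^k=z_L+\frac kN(z_L'-z_L),\qquad \alpha_k=\liminf_{L\to\infty}\frac1L\log m_L(z_L^k).
\]
We have $\alpha_0=0$. Lemma~\ref{lem:leg} with $\eta=1/L$ and Proposition~\ref{prop:kernel} give
\[
\alpha_{k+1}\ge\min\{\alpha_k,-r_+h\}+h\Lambda(v).
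\]
By induction, $\alpha_k\ge-r_+h+kh\min\{\Lambda(v),0\}$. Take $k=N$ and let $N\to\infty$.
\end{proof}

For localized data, $m(z)>0$ whenever $t>0$, by the strong maximum principle. Proposition~\ref{prop:transport} with $z_L=(1,0)$ therefore completes the proof of (i).

\subsection{Persistence at order one}

For (ii) we use legs of fixed length. The accounting then becomes the recursion of a stable queue, which we handle as in \cite{Loynes}.

Suppose that $\Lambda(v)>0$, and fix $\eta$ with $\mu(\eta)\le\Lambda(v)/2$. For an integer $N$, set
\[
z^k=kN(1,v),\qquad \zeta_k=\log q(z^k;z^{k+1})-N\mu(\eta),\qquad k\in\Z .
\]
The sequence $(\zeta_k)$ is stationary and integrable. Its forward and backward averages converge to the conditional expectation $\bar\zeta$ of $\zeta_0$ given the $\tau_{z^1}$-invariant events. By the $L^1$ convergence in Proposition~\ref{prop:kernel}, $\bar\zeta/N\to\Lambda(v)-\mu(\eta)$ in $L^1$ as $N\to\infty$. Given $\eps>0$, we may thus fix $N$ such that $\P(\bar\zeta\le0)\le\eps$.

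Iterating \eqref{eq:leg} gives, for $n\ge2$,
\[
\log m(z^n)\ge\min\big\{\log m(z^1),\ \log\eta-r_+N\big\}+\min_{1\le j<n}\sum_{k=j}^{n-1}\zeta_k .
\]
The first term is finite and does not depend on $n$. By stationarity, the second is stochastically larger than $\inf_{j\ge1}\sum_{k=-j}^{-1}\zeta_k$, which is finite on $\{\bar\zeta>0\}$. Hence
\[
\lim_{M\to\infty}\limsup_{n\to\infty}\P\big(\log m(z^n)<-M\big)\le\eps .
\]
For a general time $t$, choose $n$ with $t-nN\in[1,N+1]$, and apply \eqref{eq:leg} once more between $z^n$ and $(t,tv)$. By Lemma~\ref{lem:local}(i), $q(z^n;(t,tv))$ is bounded below by a positive random variable whose law does not depend on $t$. Since $\eps$ is arbitrary, (ii) follows.\qed

\section{Proof of Theorem \ref{thm:hom}: the linear propagation regime}\label{sec:hom}

\subsection{Re-growing in a cylinder}

Given a cylinder $\cC=(t_0,t_1]\times B$, where $B$ is a ball, let $\chi$ solve
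\[
\chi_t=\cL\chi\ \text{ in }\cC,\qquad\chi(t_0,\cdot)=1,\qquad\chi=0\ \text{ on }(t_0,t_1]\times\partial B .
\]
Then $0\le\chi\le1$. The first two lemmas below do not use coercivity. They concern families of cylinders
\begin{equation}\label{eq:cyl}
\cC_L=(t_L-s_LL,\,t_L]\times B(x_L,\rho L),\qquad z_L/L\to z,\quad s_L\to s>0,\quad\rho>0,
\end{equation}
and the associated functions $\chi_L$.

\begin{lemma}\label{lem:regrow}
If $u_L\ge e^{-o(L)}$ uniformly on the base of $\cC_L$, then $u_L(t_L,\cdot)\ge(1-o(1))\chi_L(t_L,\cdot)$ uniformly on $B(x_L,\rho L)$.
\end{lemma}

\begin{proof}
Fix $\eps\in(0,1/2)$. By Hypothesis~\ref{hyp:pos}, there is $\kappa>0$ with $f(\cdot,u)\ge\kappa u(1-\eps-u)$ on $[0,1]$. Let $y$ solve $\dot y=\kappa y(1-\eps-y)$. As its value at time $t_L-s_LL$, take the smaller of $1/2$ and the infimum of $u_L$ on the base. Then
\[
(y\chi_L)_t-\cL(y\chi_L)=\kappa y\chi_L(1-\eps-y)\le\kappa y\chi_L(1-\eps-y\chi_L)\le f(\cdot,y\chi_L).
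\]
Hence $u_L\ge y\chi_L$ in $\cC_L$. Since $y$ starts above $e^{-o(L)}$ and evolves for a time of order $L$, we have $y(t_L)\to1-\eps$. Finally, $\eps$ is arbitrary.
\end{proof}

\begin{lemma}\label{lem:interior}
Suppose that almost surely there is a family \eqref{eq:cyl} with $\sup\chi_L(t_L,\cdot)\ge1/2$ for large $L$. Then $\sup\Lambda\ge r_-$. Consequently, $\inte S=\{\Lambda>0\}$ is nonempty and has closure $S$.
\end{lemma}

\begin{proof}
Put $t_0=t_L-s_LL$, and cover $B(x_L,\rho L)$ by $O(L^d)$ unit balls with centers $y_i$ in that ball. Since $r\ge r_-$,
\[
e^{r_-(t-t_0)}\chi_L\le\sum_iW\big((t_0,y_i);\cdot\big)\quad\text{in }\cC_L .
\]
Evaluating at time $t_L$ and using Proposition~\ref{prop:kernel}, we get $r_-s\le s\sup\Lambda$. The rest follows from concavity.
\end{proof}

For the remainder of this section, $\Lambda$ is coercive. By concavity, there are $c_1,C_1>0$ with
\begin{equation}\label{eq:cone}
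\hL(t,x)\le C_1t-c_1|x| .
\end{equation}
We write $C_*$ for the constant of Lemma~\ref{lem:connect} with $K=0$, and we set $C_2=2C_*+2C_1$.

\begin{lemma}\label{lem:exit}
Almost surely, for every family \eqref{eq:cyl},
\[
1-\chi_L(z_L)\le\exp\big\{L\big(C_2s-c_1\rho+o(1)\big)\big\}.
\]
\end{lemma}

\begin{proof}
Cover the sphere $\partial B(x_L,\rho L)$ by $O(L^d)$ unit balls with centers $y_i$ on the sphere, and let
\[
w=\sum_iW\big((t_L-2s_LL,\,y_i);\cdot\big).
\]
By Lemma~\ref{lem:connect}, $w\ge e^{-2C_*s_LL}$ on the lateral boundary of $\cC_L$. Since $r\ge0$, we have $w_t\ge\cL w$. Therefore $1-\chi_L\le e^{2C_*s_LL}w$ in $\cC_L$. Proposition~\ref{prop:kernel} and \eqref{eq:cone} give
\[
w(z_L)\le\exp\big\{L\big(2C_1s-c_1\rho+o(1)\big)\big\}.\qedhere
\]
\end{proof}

Taking $s<c_1\rho/C_2$, we see that Lemma~\ref{lem:interior} applies. So $S$ is compact with nonempty interior.

\subsection{The lower bound}

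We prove both parts at once. In case (i), let $u_L=u$ and $\cO=\{t>0,\ x\in t\inte S\}$. In case (ii), let $\cO=\{t>0,\ x\in G+tS\}$. Since $G$ is open and $S$ is the closure of $\{\Lambda>0\}$, a point $(t,x)$ with $t>0$ lies in the latter set exactly when $\hL(t,x-y)>0$ for some $y\in G$. In both cases $\cO$ is open.

\step{Step 1: Moving at a loss}

Apply Proposition~\ref{prop:transport}, starting from $(1,0)$ in case (i) and from $(0,Ly)$ with $y\in G$ in case (ii). We obtain
\begin{equation}\label{eq:subexp}
\frac1L\log u_L(Lz)\to0\qquad\text{locally uniformly in }z\in\cO .
\end{equation}

\step{Step 2: Growing back}

Let $z_L/L\to z=(t,x)\in\cO$. Choose $\rho>0$, and then $0<s<c_1\rho/C_2$, such that $[t-s,t]\times\overline{B(x,\rho)}\subset\cO$. Consider the cylinders \eqref{eq:cyl} with $s_L=s$. By \eqref{eq:subexp}, Lemma~\ref{lem:regrow} applies, and $\chi_L(z_L)\to1$ by Lemma~\ref{lem:exit}. Hence $u_L(z_L)\to1$.

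\subsection{The upper bound}

We begin with (ii). Let $z_L/L\to(t,x)$ with $t>0$ and $x\notin\overline G+tS$. Use the cylinders \eqref{eq:cyl} with $s_L=t_L/L$, where $\rho$ is so large that $(r_++C_2)t<c_1\rho$. Cover $LG\cap B(x_L,\rho L)$ by $O(L^d)$ unit balls with centers $y_i$ in that set. Comparison in $\cC_L$ gives
\[
u_L(z_L)\le\sum_iW\big((0,y_i);z_L\big)+e^{r_+t_L}\big(1-\chi_L(z_L)\big).
\]
The last term tends to zero by Lemma~\ref{lem:exit}. The sum tends to zero by Proposition~\ref{prop:kernel}, because $\hL(t,x-y)<0$ on the compact set $\{y\in\overline G:|y-x|\le\rho\}$.

In case (i), Theorem~\ref{thm:exp}(i) covers bounded velocities. It remains to treat $|v|\ge R$ for one large $R$. Cover the support of $u_0$ by finitely many balls $B(y_i,1)$. By Lemma~\ref{lem:connect}, for large $L$,
\[
u\le e^{C_*L}\sum_iW\big((-L,y_i);\cdot\big)\qquad\text{for }t\ge0 .
\]
By Proposition~\ref{prop:kernel} and \eqref{eq:cone}, it follows that
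\[
u\le\eps_L:=\exp\{L(C_2-c_1R+o(1))\}\qquad\text{on }[0,L]\times\{|x|=RL\}.
\]
The function $\eps_Le^{r_+t}$ is a super-solution, and $u_0=0$ on $\{|x|\ge RL\}$. Thus $u(L,x)\le\eps_Le^{r_+L}$ for $|x|\ge RL$. This tends to zero if $c_1R>C_2+r_+$.\qed

\section{Proof of Theorem \ref{thm:flow}: incompressible flows}\label{sec:flow}

Here and in Section~\ref{sec:apriori} we use the multiparameter ergodic theorem \cite[Chapter 6]{Krengel} in the following form. If $g\ge0$ is stationary and integrable, then almost surely
\begin{equation}\label{eq:ergodic}
L^{-d-1}\int_{LQ}g\,dz\to|Q|\,\E g(0),
\end{equation}
uniformly over the boxes $Q\subset\R^{1+d}$ contained in any fixed bounded set.

\subsection{Convergence to the indicator of $S$}

Incompressibility provides an averaged substitute for Lemma~\ref{lem:exit}. Consider cylinders \eqref{eq:cyl} with $s_L=s$, and let $B_L'=B(x_L,\rho L/2)$. Take a cutoff $0\le\phi\le1$ that equals $1$ on $B_L'$, has compact support in $B(x_L,\rho L)$, and satisfies $|\nabla\phi|\le C/(\rho L)$ and $|\Delta\phi|\le C/(\rho L)^2$. Since $\nabla\cdot b=0$,
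\[
\frac d{dt}\int(1-\chi_L)\phi\,dx=\int(1-\chi_L)(\Delta\phi+b\cdot\nabla\phi)\,dx .
\]
Integrating in time and applying \eqref{eq:ergodic} to $|b|$, we get
\begin{equation}\label{eq:avg}
\limsup_{L\to\infty}\frac1{|B_L'|}\int_{B_L'}\big(1-\chi_L(t_L,x)\big)dx\le\frac{Cs}\rho .
\end{equation}
In particular, Lemma~\ref{lem:interior} applies, and $\inte S=\{\Lambda>0\}\ne\emptyset$.

Let $v\in\inte S$ and $z_L=(L,Lv)$. For small $\rho$ and $s$, Theorem~\ref{thm:exp}(i) shows that $u\ge e^{-o(L)}$ on the base of $\cC_L$. We combine Lemma~\ref{lem:regrow} with \eqref{eq:avg} and let $s\to0$. This shows that the average of $u(L,\cdot)$ over $B_L'$ tends to $1$. Outside $S$, $u(t,tv)\to0$ by Theorem~\ref{thm:exp}(i). The boundary of the convex set $S$ is negligible, so the convergence in $L^1_{\rm loc}$ follows.

\subsection{Acceleration in a Gaussian shear flow}

Choose $h>0$ such that the correlation of $V(0)$ and $V(y)$ is at least $1/2$ for $y\in[0,h]$. Conditioning on $V(0)$ shows that $\P(\min_{[0,h]}V\ge K)>0$ for every $K$. Fix $K$. By ergodicity, there is almost surely an interval $J$ of length $h$ on which $V\ge K$. Let $y_0$ be its center and let $K'=\max_JV$.

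Consider the diffusion with generator $\cL$ started at $(0,y_0)$. Its second coordinate stays in $J$ up to time $n$ with probability at least $ce^{-\pi^2n/h^2}$. Independently, the Brownian part of its first coordinate at time $n$ is at most $n$ in absolute value, with probability at least $1/2$ for large $n$. On these two events, the diffusion ends in
\[
[-(K'+1)n,\,-(K-1)n]\times J .
\]
Cover this rectangle by $O(n)$ unit balls $B(y_i,1)$. Since $r\ge0$, the Feynman-Kac formula gives
\[
\sum_iW\big((0,y_i);(n,(0,y_0))\big)\ge ce^{-\pi^2n/h^2}.
\]
By Proposition~\ref{prop:kernel}, $\Lambda(v_K)\ge-\pi^2/h^2$ for some $v_K$ with $|v_K|\ge K-1$.

Now fix $v_0$ with $\Lambda(v_0)>0$, and let $\theta=\Lambda(v_0)/(\Lambda(v_0)+\pi^2/h^2)$. By concavity, $(1-\theta)v_0+\theta v_K\in S$. Since $K$ is arbitrary, $S$ is unbounded.\qed

\section{Proof of Theorem \ref{thm:counter}: a medium without a speed}\label{sec:counter}

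\step{Step 1: Two barriers}

Let $v\in\{3,4\}$ and write $\xi=x-vt-x_0$. Start from the function $(e^{-4|\xi|}-e^{-4})_+/(1-e^{-4})$. Modify it on the set where it exceeds $0.8$, keeping its values there in $[0.8,0.9]$, so as to obtain a function $\varphi$ that is $C^2$ on $(-1,1)$.

Where $0<\varphi\le0.8$ and no change was made, we have $\varphi''=4|\varphi'|$, and so $\varphi''+v\varphi'\ge0$. On the rest of $(-1,1)$, $g(\varphi)$ is bounded away from zero. Hence there is $a_+>1$ such that, for both values of $v$,
\[
\varphi''+v\varphi'+a_+g(\varphi)\ge0\qquad\text{on }(-1,1).
\]
Thus $\varphi(\xi)$ is a sub-solution of \eqref{eq:counter} as long as $a=a_+$ on the strip $\{|\xi|\le1\}$.

Next let $\psi(\xi)=\min\{1,e^{-\xi}\}$. For $\xi>0$ we have $\psi_t-\psi_{xx}=(v-1)\psi\ge2\psi$. Moreover, $g(\psi)\le\psi$ everywhere and $g(\psi)=0$ for $\xi\ge1$. Thus $\psi(\xi)$ is a super-solution of \eqref{eq:counter} as long as $a=1$ on the strip $\{0\le\xi\le1\}$.

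Neither barrier requires any information on $a$ outside its strip.

\step{Step 2: The medium}

Choose $s_1>10$ and $s_{k+1}\ge s_k^3$ such that the numbers $1/s_k$ are linearly independent over $\mathbb Q$. Let $v_k=3$ for odd $k$ and $v_k=4$ for even $k$. On $\Omega=(\R/\Z)^{\mathbb N}$ with its Haar measure, define
\[
(\tau_{(t,x)}\omega)_k=\omega_k+\frac{x-v_kt}{s_k}.
\]
No nontrivial character of $\Omega$ is invariant, so this action is ergodic.

Fix Lipschitz functions $F^\pm:[-5,5]\to[1,a_+]$ such that
\[
\begin{aligned}
&F^+=a_+\ \text{on }[-3,-1],&\qquad&F^+=1\ \text{outside }(-4,-1/2),\\
&F^-=1\ \text{on }[0,1],&\qquad&F^-=a_+\ \text{outside }(-1/2,2).
\end{aligned}
\]
Let $F_k^\pm$ be their $s_k$-periodic extensions, equal to $1$ and $a_+$ respectively in the gaps. With $\xi_k=x-v_kt+s_k\omega_k$, set
\[
a_0=1,\qquad a_k=\min\big\{\max\{a_{k-1},F_k^+(\xi_k)\},\ F_k^-(\xi_k)\big\},\qquad a=\limsup_{k\to\infty}a_k .
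\]
These fields are stationary, take values in $[1,a_+]$, and have a common Lipschitz constant. Working modulo $s_k$, we have
\[
a_k=a_+\ \text{ if }\xi_k\in[-3,-1],\qquad a_k=1\ \text{ if }\xi_k\in[0,1],\qquad a_k=a_{k-1}\ \text{ if }\xi_k\notin[-4,2].
\]

\step{Step 3: Trapping the front}

Let $t_k=s_k^2$ and $D_k=[0,t_k]\times[-5t_k,5t_k]$. The probability that $D_k$ meets one of the strips $\{\xi_j\in[-4,2]\bmod s_j\}$ with $j>k$ is at most
\[
C\sum_{j>k}\frac{t_k}{s_j}\le\frac C{s_k}.
\]
By the Borel-Cantelli lemma, almost surely $a=a_k$ on $D_k$ for all large $k$.

Choose $x_k\in[0,s_k)$ with $x_k+s_k\omega_k\in s_k\Z$. At $t=0$ we have
\begin{equation}\label{eq:trap}
\varphi(x-v_kt-x_k+s_k+2)\le u(t,x)\le\psi(x-v_kt-x_k).
\end{equation}
Up to time $t_k$, the strips of these two barriers stay in $D_k$, and $a_k$ has the required value on each of them. So \eqref{eq:trap} persists up to time $t_k$. It follows that $|X(t_k)-v_kt_k|\le s_k+2$, and therefore $X(t_k)/t_k-v_k\to0$.\qed

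\section{A priori bounds and the growth rate of the linear problem}\label{sec:apriori}

\subsection{The local estimates}

\begin{proof}[{\bf Proof of Lemma \ref{lem:local}}]
(i) We use a ball that follows $\gamma$ and whose radius $R(s)=\min\{1+s-t,2\}$ grows from $1$ to $2$. For a spatial point $y$, let
\[
\xi=\frac{y-\gamma(s)}{R(s)},\qquad h=1-|\xi|^2,\qquad\phi=h_+^2 .
\]
Where $h>0$,
\[
\cL\phi+r\phi-\phi_s=\frac{8\,\xi\cdot A\xi-4h\tr A}{R^2}+\frac{4h}R\,\xi\cdot\big(b-\dot\gamma-\dot R\xi\big)+rh^2 .
\]
Write $k(s)=\beta(s,\gamma(s))+|\dot\gamma(s)|^2\ge1$. Using Young's inequality twice, we bound the right hand side from below by
\[
\lambda|\xi|^2-Ch-Ckh^2\ \ge\ \lambda-Ch-Ckh^2\ \ge\ -Ck\,\phi .
\]
Hence $\phi\exp\{-C\int_t^sk\}$ is a sub-solution of \eqref{eq:lin}. At time $t$ it lies below $\1_{B(x,1)}$. At time $t'$ we have $\phi\ge9/16$ on $B(x',1)$. This factor is absorbed into the exponential, because $\int_t^{t'}k\ge1$.

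(ii) We use the Harnack inequality of Krylov and Safonov \cite{KS}. It states that a nonnegative solution of \eqref{eq:lin} in $(-1,1]\times B(0,2)$, with $|b|,|r|\le1$, satisfies $w(0,0)\le C(d,\lambda)\,w(1,y)$ for $|y|\le1$.

Let $n=\lceil\beta(z')\rceil$ and $y\in B(x',1)$. Divide the segment from $z'$ to $(t'+1,y)$ into $n$ equal steps. Each step lasts $1/n$ and has spatial length at most $n^{-1/2}$. After a parabolic rescaling of space by the factor $n^{1/2}$, the coefficients $b$ and $r$ are at most $1$ in size on the cylinders involved. Applying the inequality $n$ times gives $W(z;z')\le C^nW(z;(t'+1,y))$.
\end{proof}

\begin{proof}[{\bf Proof of Lemma \ref{lem:connect}}]
By Hypothesis~\ref{hyp:medium}, $\beta(t,x)\le\beta_1(t)+\beta_2(t,x)$, where $\beta_1$ and $\beta_2$ are stationary. Their suprema over unit cubes belong to $L^1(\P)$ and $L^p(\P)$ respectively. The Borel-Cantelli lemma, applied on $\Z$ and on $\Z^{1+d}$, gives $\sup_{|z|\le L}\beta=o(L)$.

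For the second claim, let $\ell=t'-t$ and $\varrho(s)=\min\{s,\ell-s\}$. For $y\in B(0,1)$, consider the path
\[
\gamma_y(t+s)=x+\frac s\ell(x'-x)+\varrho(s)\,y,\qquad0\le s\le\ell .
\]
These paths join $z$ to $z'$ with speed at most $K+1$. They all lie in one box $Q=[t,t']\times Q'$, where $Q'$ has side at most $C(K+1)\ell$. Since $\ell\ge\delta L$, the ergodic theorem \eqref{eq:ergodic} gives, for large $L$,
\[
\int_t^{t'}\beta_1\le C\ell,\qquad\int_Q\beta_2^p\le C_K\ell^{d+1}.
\]
If $y$ is uniform in $B(0,1)$, then $\gamma_y(t+s)$ is uniform in a ball of radius $\varrho(s)$. By H\"older's inequality, first in space and then in time, the average over $y$ of $\int_t^{t'}\beta_2(s,\gamma_y(s))ds$ is at most
\[
C\Big(\int_0^\ell\varrho(s)^{-\frac d{p-1}}ds\Big)^{\frac{p-1}p}\Big(\int_Q\beta_2^p\Big)^{\frac1p}
\le C_K\,\ell^{\frac{p-1-d}p}\,\ell^{\frac{d+1}p}=C_K\ell .
\]
The first integral converges because $p>d+1$. We choose a path that does no worse than the average and apply Lemma~\ref{lem:local}(i).
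\end{proof}

\subsection{The limit of the kernel}

\begin{proof}[{\bf Proof of Proposition \ref{prop:kernel}}]\mbox{}

\step{Step 1: A fixed velocity}

Let $\xi=(1,v)$ and $Y_n=\log q(0;n\xi)$. By \eqref{eq:super}, $Y_{n+k}\ge Y_n+Y_k\circ\tau_{n\xi}$. By \eqref{eq:super} and Lemma~\ref{lem:local}(i),
\begin{equation}\label{eq:Ybounds}
-C\int_0^n\big(\beta(s\xi)+|v|^2\big)ds\le Y_n\le r_+n .
\end{equation}
Since $\E\beta<\infty$, Kingman's theorem \cite{Kingman} shows that $Y_n/n$ converges almost surely and in $L^1$ to a $\tau_\xi$-invariant limit $\Lambda(v,\omega)$.

Fix $z=(t,x)$ and an integer $k\ge|t|+1$. For $n>2k$,
\[
q(z;z+n\xi)\ge q(z;k\xi)\ q\big(k\xi;(n-k)\xi\big)\ q\big((n-k)\xi;z+n\xi\big).
\]
The first and third factors are positive, and their laws do not depend on $n$. Taking logarithms, dividing by $n$ and passing to the limit in probability, we find $\Lambda(v,\tau_z\omega)\ge\Lambda(v,\omega)$ almost surely. The two sides have the same law, so they are equal. By ergodicity, $\Lambda(v)$ is deterministic.

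\step{Step 2: Concavity}

Let $\xi'=(1,v')$. We have $q(0;n\xi+n\xi')\ge q(0;n\xi)\,q(n\xi;n\xi+n\xi')$. Taking expectations of the logarithms gives
\[
2\Lambda\Big(\frac{v+v'}2\Big)\ge\Lambda(v)+\Lambda(v').
\]
By \eqref{eq:Ybounds}, $\Lambda$ is locally bounded. It is therefore concave and continuous.

\step{Step 3: Uniformity in the endpoints}

For $v\in\mathbb Q^d$ and rational $\delta>0$, choose $N$ such that the event
\[
E_{v,\delta}=\big\{|Y_n-n\Lambda(v)|\le\delta n\ \text{ for all }n\ge N\big\}
\]
has positive probability. Call a point $\zeta\in\R^{1+d}$ \emph{good} if $\tau_\zeta\omega\in E_{v,\delta}$. We apply \eqref{eq:ergodic} to the indicator of the good points. Almost surely, for all such $v$ and $\delta$, every box $LQ$ with $|Q|>0$ contains a good point once $L$ is large.

Let $z_L/L\to z$ and $z_L'/L\to z'$, where $z'-z=T\xi_0$ with $T>0$ and $\xi_0=(1,v_0)$. Set $K=2|v_0|+1$. Fix a rational $\delta\in(0,T/4)$, and $v\in\mathbb Q^d$ with $2T|v-v_0|\le\delta/10$.

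For the lower bound, take a good point $\zeta$ within distance $\delta L/10$ of $L(z+\delta\xi_0)$. Let
\[
\zeta'=\zeta+\lfloor(T-2\delta)L\rfloor(1,v),
\]
which is within $\delta L/4$ of $L(z'-\delta\xi_0)$ for large $L$. The segments from $z_L$ to $\zeta$ and from $\zeta'$ to $z_L'$ last between $\delta L/2$ and $2\delta L$, and they have speed at most $K$. By \eqref{eq:super} and Lemma~\ref{lem:connect},
\[
\liminf_{L\to\infty}\frac1L\log q(z_L;z_L')\ge(T-2\delta)\big(\Lambda(v)-\delta\big)-4C_K\delta .
\]

For the upper bound, take instead a good point $\zeta$ within $\delta L/10$ of $L(z-\delta\xi_0)$, and let $\zeta'=\zeta+\lfloor(T+2\delta)L\rfloor(1,v)$. With $z_L''=(t_L'+1,x_L')$, we have
\[
q(\zeta;\zeta')\ge q(\zeta;z_L)\,q(z_L;z_L'')\,q(z_L'';\zeta').
\]
Lemma~\ref{lem:connect} applies to the outer factors as before. By Lemma~\ref{lem:local}(ii) and $\beta(z_L')=o(L)$, the middle factor is at least $e^{-o(L)}W(z_L;z_L')$. Hence
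\[
\limsup_{L\to\infty}\frac1L\log W(z_L;z_L')\le(T+2\delta)\big(\Lambda(v)+\delta\big)+4C_K\delta .
\]
We let $\delta\to0$, and conclude by the continuity of $\Lambda$ and the inequality $q\le W$.
\end{proof}

\appendix

\section{Appendix: Coercivity of $\Lambda$}\label{app:coercive}

We prove Proposition~\ref{prop:coercive}.

\subsubsection*{Drifts that are bounded in space}

For $v\ne0$ and $e=v/|v|$, the function
\[
\exp\Big\{1-e\cdot x+\int_0^t\big(r_++\lambda^{-1}+\|b(s,\cdot)\|_\infty\big)ds\Big\}
\]
is a super-solution of \eqref{eq:lin} that lies above $\1_{B(0,1)}$ at time $0$. We evaluate its logarithm at $(n,nv)$ and take expectations. This gives
\[
\Lambda(v)\le r_++\lambda^{-1}+\E\|b(0,\cdot)\|_\infty-|v| ,
\]
which proves (a).

\subsubsection*{Gaussian drifts}

The argument is in the spirit of greedy lattice animals \cite{CGGK}. It shows that a fast path must cross many cells in which the drift is of no help. In this part, $|\cdot|$ applied to positions, velocities and displacements is the maximum norm.

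Let $n$ be a large integer and $N=\lfloor n|v|/2\rfloor$, with $|v|$ so large that $N\ge n$. By the Feynman-Kac formula,
\begin{equation}\label{eq:FK}
W\big(0;(n,nv)\big)\le e^{r_+n}\,\mathbf P\big(|Z_n|<1\big),\qquad dZ_s=-b(n-s,Z_s)\,ds+dM_s,\quad Z_0=nv .
\end{equation}
Here $\mathbf P$ is the law of the diffusion in the given medium. The process $M$ is a continuous martingale whose quadratic variation has derivative $2A\le2\lambda^{-1}I$.

\step{Step 1: The drift along routes}

For $(k,j)\in\Z^{1+d}$, let $B(k,j)$ be the supremum of the Euclidean norm of $b$ on $\{|t-k|\le2,\ |x-j|\le2\}$. A \emph{route} is a sequence $(k_l,j_l)_{l=1}^N$ in $\Z^{1+d}$ such that
\[
n\ge k_1\ge\dots\ge k_N\ge0,\qquad j_1=\lfloor nv\rfloor,\qquad|j_{l+1}-j_l|=1,
\]
and the $j_l$ are distinct. There are at most $2^{N+n}3^{dN}\le(4\cdot3^d)^N$ routes.

For a given route, $\sum_lB(k_l,j_l)$ has expectation at most $CN$. It is the supremum of the Gaussian variables $\sum_le_l\cdot b(z_l)$, over unit vectors $e_l$ and points $z_l$ in the corresponding cells. Because the $j_l$ are distinct, each of these variables has variance at most
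\[
C\sum_{l,l'}\Psi\big((|j_l-j_{l'}|-4)_+\big)\le CN .
\]
The Borell-TIS inequality \cite[Theorem 2.1.1]{AdlerTaylor} states that the supremum of a bounded centered Gaussian family with variances at most $\sigma^2$ exceeds its mean by $y$ with probability at most $e^{-y^2/2\sigma^2}$. We apply it after subtracting the constant mean of $b$, and take a union bound. We find $K\ge1$, independent of $n$ and $v$, such that with $\P$-probability at least $1-2^{-N}$,
\begin{equation}\label{eq:routes}
\sum_{l=1}^NB(k_l,j_l)\le KN\qquad\text{for every route.}
\end{equation}

\step{Step 2: A fast path has many martingale increments}

Assume \eqref{eq:routes} and $|v|\ge33K$, so that $N\ge16Kn$. Let $\sigma_0=0$, and let $\sigma_{i+1}$ be the first time after $\sigma_i$ at which $|Z-Z_{\sigma_i}|=1$. Consecutive cells $\lfloor Z_{\sigma_i}\rfloor$ are equal or adjacent.

Suppose that $|Z_n|<1$. Erase the loops from the sequence of cells with $\sigma_i\le n$, keeping the last visit to each retained cell. This leaves indices $i_1<i_2<\cdots$ whose cells are distinct and consecutively adjacent. There are at least $n|v|-5>N$ of them. The first $N$ define a route, with $k_l=\lfloor n-\sigma_{i_l}\rfloor$. The corresponding steps $[\sigma_{i_l},\sigma_{i_l+1}]$ lie in $[0,n]$ and have disjoint interiors.

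By \eqref{eq:routes}, at least $N/2$ of these steps have $B(k_l,j_l)\le2K$. At most $N/4$ of them last longer than $4n/N$, and $4n/N\le1/(4K)$. So there are at least $N/4$ steps during which the drift moves $Z$ by at most $1/2$. During each of these, $M$ moves by at least $1/2$.

\step{Step 3: The cost of these increments}

Let $\varsigma_0=0$, and let $\varsigma_{l+1}$ be the first time after $\varsigma_l$ at which $|M-M_{\varsigma_l}|=1/5$. Each of the steps found above contains one of these times in its interior. Hence $\varsigma_{\lceil N/4\rceil}\le n$.

By Doob's inequality, there is $s_0=s_0(d,\lambda)>0$ such that $\varsigma_{l+1}-\varsigma_l\ge s_0$ with conditional probability at least $1/2$. So the conditional expectation of $e^{-(\varsigma_{l+1}-\varsigma_l)}$ is at most $\vartheta:=(1+e^{-s_0})/2<1$. Markov's inequality gives
\[
\mathbf P\big(|Z_n|<1\big)\le e^n\vartheta^{N/4}.
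\]
This holds with $\P$-probability tending to $1$, and $\Lambda$ is deterministic. We conclude from \eqref{eq:FK} that
\[
\Lambda(v)\le r_++1-\frac{|v|}8\log\frac1\vartheta\qquad\text{for }|v|\ge33K ,
\]
which proves (b).\qed

\end{document}
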